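\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\TV}{\mathrm{TotVar}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\title{Uniform $\mathbf L^1$ Stability of Large BV Solutions\\ for General $2\times2$ Systems of Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a strictly hyperbolic system of two conservation laws in one space dimension, with an arbitrary smooth flux. The characteristic fields may change convexity any number of times. We prove that, for every $M$, initial data with total variation at most $M$ and sufficiently small amplitude generate unique global Liu-admissible solutions. These depend Lipschitz continuously on the data in $\mathbf L^1$, with a constant independent of time. Such a statement was previously available for small total variation, or for systems with special structure, such as the convective part of the granular flow model studied by Ancona, Caravenna and Christoforou.

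The proof uses a semilinear relaxation system whose travelling waves are exactly aligned with an explicit frame of eigenvectors. Its linearization splits into two scalar kinetic equations. The main estimate shows that a perturbation can interact substantially with the waves of its own family only if these waves undergo a definite amount of cancellation.
\end{abstract}

\noindent\emph{Keywords:} conservation laws; large $BV$; $\mathbf L^1$ stability; non genuinely nonlinear systems; relaxation.

\noindent\emph{2020 MSC:} 35L65; 35L45; 35B35.

\section{Introduction}

We study the Cauchy problem for a strictly hyperbolic system of two conservation laws,
\begin{equation}\label{sys}
u_t+f(u)_x=0,\qquad u(0,\cdot)=\bar u,
\end{equation}
with data of small amplitude and large total variation. A motivating example is the granular flow model of Hadeler and Kuttler \cite{HK}, which in one dimension reads
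\begin{equation}\label{gran}
h_t-(hp)_x=(p-1)h,\qquad p_t+((p-1)h)_x=0 .
\end{equation}
Its first characteristic field changes convexity across the line $p=1$. Amadori and Shen \cite{AS} constructed global solutions with arbitrarily large variation when $h$ is small. For data close to $(h,p)=(0,1)$, Ancona, Caravenna and Christoforou \cite{ACC} obtained Lipschitz dependence on the data. Their constant is uniform in time for the convective part of \eqref{gran}, and grows exponentially when the source is included.

The result of \cite{ACC} combines two features that are usually treated separately: the variation is large, and the fields are neither genuinely nonlinear nor linearly degenerate. Its proof relies on the geometry of \eqref{gran}, whose wave curves are almost straight near the lines of degeneracy. In this paper we show that no such geometry is needed. \emph{Every} strictly hyperbolic $2\times2$ system of conservation laws generates a uniformly Lipschitz flow on data of arbitrarily large variation and sufficiently small amplitude (Theorem~\ref{main}). This covers the convective part of \eqref{gran} near $(0,1)$ and, for instance, one-dimensional elastodynamics with any smooth stress of positive derivative.

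For small total variation and genuinely nonlinear or linearly degenerate fields, $\mathbf L^1$ stability was proved by a homotopy method in \cite{BC,BCP} and by a Lyapunov functional in \cite{BLY}. A class of $2\times2$ systems with inflections was treated in \cite{AM}. The general small variation theorem is due to Bianchini and Bressan \cite{BB}, and uniqueness among Liu-admissible solutions to Bressan and De Lellis \cite{BDL}.

For large variation, Lipschitz estimates are known near fixed patterns of large waves \cite{BC2,LT}, for Temple systems \cite{BaB}, and for some equations of gas dynamics \cite{CR}. The existence theory for small amplitude goes back to Glimm and Lax \cite{GL}; see also \cite{Sch,Ch}. The recent uniqueness and stability results for such solutions in \cite{BMV,CFK} require genuine nonlinearity. The restriction to two equations cannot simply be dropped: for three equations, resonances can amplify bounded variation by an arbitrary factor at arbitrarily small amplitude \cite{JMR}.

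The estimates of the small variation theory close because the total variation multiplies every error term. When it is large, a perturbation of one family may generate a larger perturbation of the other, and this may repeat indefinitely. We control the process in three steps.
\begin{enumerate}
\item[(i)] A Lagrangian change of the space variable removes the quadratic coupling between different families. The coefficients of the transversal interactions then have the size of the amplitude.
\item[(ii)] We modify the relaxation system of Jin and Xin \cite{JX}, replacing the equilibrium flux by its linearization at a suitable base point. Travelling waves are then exactly tangent to the eigenvectors at that point. This takes the place of the center manifold decompositions of \cite{BB,Bi2}. The only remaining interactions are determinants of two solutions of one scalar equation, that is, the area terms of \cite{BB1,BB}.
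\item[(iii)] The usual bound for an area term is proportional to the total variation. We prove that the term is \emph{small} on each time interval, however long, during which little cancellation occurs (Lemma~\ref{local}). Finitely many such intervals, their number depending only on $M$, cover the whole evolution.
\end{enumerate}
Steps (ii) and (iii) are the main new ingredients. The second of them uses standard coupling arguments for Markov processes \cite{Lin}. We do not treat source terms, and we do not try to optimize the dependence of the constants on $M$.

Section~\ref{s2} contains the statements, the normal form and the relaxation system. Section~\ref{s3} gives the interaction estimates for scalar kinetic equations. Section~\ref{s4} proves uniform bounds for the relaxation system, and Section~\ref{s5} passes to the limit and proves uniqueness. Two elementary facts are collected in the Appendix.

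\section{Preliminaries and main results}\label{s2}

\subsection{Admissible solutions and the main theorem}

The flux $f$ is smooth near $0\in\R^2$, and $A(u)=Df(u)$ has real eigenvalues $\lambda_1(u)<\lambda_2(u)$. The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $f$, while $C_M$ may also depend on $M$. Set
\[
\cD(M,\delta)=\{u:\R\to\R^2\ :\ \TV\{u\}\le M,\ \|u\|_{\mathbf L^\infty}\le\delta\}.
\]

Two small states $u^\pm$ with $f(u^+)-f(u^-)=s(u^+-u^-)$ lie on a Hugoniot curve issuing from $u^-$. The shock is \emph{Liu-admissible} \cite{Liu} if $s$ does not exceed the speed of the shock from $u^-$ to any intermediate point of that curve. An \emph{admissible solution} is a weak solution of \eqref{sys}, continuous in time with values in $\mathbf L^1_{loc}$ and taking values in some $\cD(M,\delta)$, whose approximate jumps are Liu-admissible. Such a function is locally $BV$ in $(t,x)$, and $\|u(t)-u(s)\|_{\mathbf L^1}\le CM|t-s|$. We shall use the following known fact \cite{Bi1,BB}: every Riemann problem with small data $u^\pm$ has a self-similar admissible solution with total variation at most $C|u^+-u^-|$.

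\begin{theorem}\label{main}
There is a constant $C_0$, depending only on $f$, with the following property. For every $M\ge1$ there exist $\delta,L>0$ such that:
\begin{enumerate}
\item[(i)] For each $\bar u\in\cD(M,\delta)$, problem \eqref{sys} has an admissible solution $\cS_t\bar u$, defined for all $t\ge0$, with
\[
\TV\{\cS_t\bar u\}\le C_0M,\qquad \|\cS_t\bar u\|_{\mathbf L^\infty}\le L\|\bar u\|_{\mathbf L^\infty}.
\]
\item[(ii)] For all $\bar u,\bar v\in\cD(M,\delta)$ and all $t,s\ge0$,
\[
\|\cS_t\bar u-\cS_s\bar v\|_{\mathbf L^1}\le L\big(\|\bar u-\bar v\|_{\mathbf L^1}+|t-s|\big).
\]
\item[(iii)] Every admissible solution with datum $\bar u\in\cD(M,\delta)$ and values in $\cD(C_0M,L\delta)$ coincides with $\cS_t\bar u$.
\end{enumerate}
\end{theorem}

One may decrease $\delta$ while keeping $L$ fixed. Applying the theorem also with $C_0M$ in place of $M$, one sees that for small $\delta$ the union of these trajectories is an invariant domain on which $\cS$ is a uniformly Lipschitz semigroup.

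\subsection{A normal form}

After linear changes of $u$ and $(t,x)$, we may assume
\[
f(0)=0,\qquad A(0)=\mathrm{diag}(\mu_1,\mu_2),\qquad \mu_1=-\tfrac12,\quad \mu_2=\tfrac12 .
\]

\begin{lemma}\label{normal}
It suffices to prove Theorem~\ref{main} when
\begin{equation}\label{nf}
\partial_{u_1}\partial_{u_2}f(0)=0 .
\end{equation}
\end{lemma}

\begin{proof}
We use the transformation to Lagrangian coordinates \cite{W}. Let $b=(-\partial_{12}f_2(0),\partial_{12}f_1(0))$. For a weak solution $u$ of small amplitude, define a Lipschitz function $y(t,x)$ and a new unknown $\tilde u$ by
\[
dy=(1+b\cdot u)\,dx-b\cdot f(u)\,dt,\qquad y(0,0)=0,\qquad \tilde u(t,y)=\frac{u}{1+b\cdot u}.
\]
With $\tilde f(\tilde u)=f(u)-(b\cdot f(u))\tilde u$ we have $u\,dx-f(u)\,dt=\tilde u\,dy-\tilde f(\tilde u)\,dt$. Hence $\tilde u$ is a weak solution of the system with flux $\tilde f$. The expansion
\[
\tilde f(\tilde u)=A(0)\tilde u+(b\cdot\tilde u)A(0)\tilde u-(b\cdot A(0)\tilde u)\tilde u+\tfrac12D^2f(0)(\tilde u,\tilde u)+O(|\tilde u|^3)
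\]
shows that $\tilde f$ satisfies \eqref{nf}. The inverse transformation has the same form, with $-b$ in place of $b$.

Amplitude and variation change by at most a fixed factor. At an approximate jump the blow-ups of $y$ converge to a piecewise linear function, so approximate jumps correspond to each other. Hugoniot curves correspond as well, and the new speed $(1+b\cdot u^-)s-b\cdot f(u^-)$ is increasing in $s$. Thus admissibility is preserved, and statements (i) and (iii) transfer.

To transfer (ii), let $x_u(t,y)$, $x_v(t,y)$ be the inverse coordinates of two solutions, and let $d=\|\bar u-\bar v\|_{\mathbf L^1}$. If $X,X'$ are increasing maps with derivatives close to $1$, then
\begin{equation}\label{comp}
\|g\circ X-g\circ X'\|_{\mathbf L^1}\le C\,\TV\{g\}\,\|X-X'\|_{\mathbf L^\infty}.
\end{equation}
At time $0$ we have $|x_u-x_v|\le Cd$, so $\|\tilde u(0)-\tilde v(0)\|_{\mathbf L^1}\le CMd$. The theorem for $\tilde f$ gives $\|\tilde u(t)-\tilde v(t)\|_{\mathbf L^1}\le C_Md$. Both partial derivatives of $x_u-x_v$ are $O(|\tilde u-\tilde v|)$. Its limit as $y\to-\infty$ is therefore independent of $t$, and $|x_u-x_v|\le C_Md$ for all times. A second use of \eqref{comp} gives (ii).
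\end{proof}

From now on we assume \eqref{nf}. Let $r_i(u)$ be the right eigenvector whose $i$-th component is $1$, let $l_1,l_2$ be the dual basis, and write $i'=3-i$. The identities
\begin{equation}\label{eig}
d\lambda_i=l_i\cdot D^2f(du,r_i),\qquad (\lambda_{i'}-\lambda_i)\,l_i\cdot dr_{i'}=l_i\cdot D^2f(du,r_{i'})
\end{equation}
and the normalization of $r_i$ give
\begin{equation}\label{van}
D\lambda_i\,r_{i'}=0,\qquad l_i\cdot Dr_{i'}\,r_i=0,\qquad l_i\cdot Dr_i=0\qquad\text{at }u=0 .
\end{equation}

\subsection{The relaxation system}

For $(U,F)\in\R^2\times\R^2$ near the origin, the implicit function theorem defines a \emph{base point} $u=u(U,F)$ by
\[
F=f(u)+\big(\mathrm{tr}A(u)\,I-A(u)\big)(U-u).
\]
We put
\[
R(U,F)=f(u)+A(u)(U-u)-F,\qquad R_i=l_i(u)\cdot R .
\]
Until Section~\ref{s5}, $\lambda_i,r_i,l_i$ are evaluated at the base point. By definition,
\begin{equation}\label{param}
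U=u+\sum_i\frac{R_i\,r_i}{\lambda_i-\lambda_{i'}},\qquad F=f(u)+\sum_i\frac{\lambda_{i'}R_i\,r_i}{\lambda_i-\lambda_{i'}} .
\end{equation}
In particular $F=f(U)-R+O(|R|^2)$, and $(U,R)$ may be used as coordinates in place of $(U,F)$.

We have $dR=A\,dU-dF+D^2f(du,U-u)$. Insert this in $dR_i=l_i\cdot dR+dl_i\cdot R$ and use \eqref{eig}, \eqref{param}. The terms containing $R_{i'}$ cancel, and we obtain the key identity
\begin{equation}\label{key}
dR_i=\lambda_i\,l_i\cdot dU-l_i\cdot dF+R_i\,\omega_i,\qquad \omega_i=\frac{d\lambda_i}{\lambda_i-\lambda_{i'}}-l_i\cdot dr_i .
\end{equation}

Our approximation of \eqref{sys} is
\begin{equation}\label{rel}
U_t+F_x=0,\qquad F_t+U_x=\frac1\eps R(U,F).
\end{equation}
By scaling we may take $\eps=1$. With $v^\pm=U\pm F$ and $\partial_\pm=\partial_t\pm\partial_x$, the system becomes
\begin{equation}\label{rel1}
\partial_\pm v^\pm=\pm R(v),\qquad v=(v^+,v^-).
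\end{equation}
Let $\cK(M,\delta)$ be the set of smooth pairs $(U,R)$, functions of $x$, such that
\begin{gather*}
\|U\|_{\mathbf L^\infty}\le\delta,\qquad \|U_x\|_{\mathbf L^1}\le M,\qquad \big\||R|+|U_x|+|R_x|\big\|_{\mathbf L^\infty}\le\delta,\\
\|R_x\|_{\mathbf L^1}+\|R-\tfrac34U_x\|_{\mathbf L^1}\le\delta .
\end{gather*}
This set is convex.

\begin{theorem}\label{kin}
There is $C_*\ge1$, depending only on $f$, such that for every $M\ge1$ there exist $\delta_*>0$ and $L_*\ge1$ with the following properties. If $0<\delta\le\delta_*$, the solution of \eqref{rel1} with data in $\cK(M,\delta)$ is global and remains in $\cK(C_*M,L_*\delta)$. Any two such solutions satisfy, for all $a<b$ and $t\ge0$,
\begin{equation}\label{kinlip}
\int_a^b\big(|U-\tilde U|+|R-\tilde R|\big)(t,x)\,dx\le L_*\int_{a-t}^{b+t}\big(|U-\tilde U|+|R-\tilde R|\big)(0,x)\,dx .
\end{equation}
\end{theorem}

\section{Basic interaction estimates}\label{s3}

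This section concerns the scalar kinetic equation for $a=(a^+,a^-)$,
\begin{equation}\label{K}
\partial_\pm a^\pm=\pm(k^-a^--k^+a^+)+Q_a^\pm ,
\end{equation}
on a time interval $J=[t_0,t_1]$. The rates $k^\pm(t,x)\in[\frac15,\frac45]$ are continuous, and we extend them to later times in any way. Solutions are bounded, of class $C^1$, and integrable in $x$. Write $|a|=|a^+|+|a^-|$, and let $\|\cdot\|$ be the $\mathbf L^1$ norm in $x$. Set
\[
\|Q\|_J=\int_J\|Q(t)\|\,dt,\qquad N_J(a)=\|a(t_0)\|+\|Q_a\|_J,\qquad a\wedge b=a^+b^--a^-b^+ .
\]

Equation \eqref{K} describes a particle which moves with velocity $\sigma=\pm1$ and reverses it at rate $k^\sigma$. Its state is a point $z=(x,\sigma)$. Let $G^s_z(t)$ be its law at time $t$ when it starts from $z$ at time $s$, with $G^s_z(t)=0$ for $t<s$. By Duhamel's formula, $a$ is a superposition of the $G^s_z$ with total weight $N_J(a)$. In particular $\|a(t)\|\le N_J(a)$.

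The \emph{overlap} of two probability measures is the mass of their minimum. The overlap of two solutions without source is nondecreasing in time. For a time-dependent measure $W$ on pairs of states, with positions $x,y$, we set
\[
\cO_J(W)=\int_J|W(t)|\big(\{|x-y|\le1\}\big)\,dt ,\qquad \cO_J(a,b)=\cO_J(a\otimes b-b\otimes a).
\]

\begin{lemma}\label{trace}
Let $W=a\otimes b$, where $a,b$ solve two equations of the form \eqref{K}, or let $W=a\otimes b-b\otimes a$, where the rates are the same. Then
\[
\int_J\!\int\big(|W^{+-}|+|W^{-+}|\big)(t,x,x)\,dx\,dt\le C\cO_J(W)+CN_J(a)\Big(\|Q_b\|_J+\sup_{t,x}\int_{x-1}^{x+1}|b|\,dy\Big).
\]
\end{lemma}

\begin{proof}
We have $(\partial_t+\partial_x-\partial_y)|W^{+-}|\le C|W|+|Q_W|$, where $Q_W$ consists of $Q_a\otimes b$, $a\otimes Q_b$ and possibly their transposes. Multiply by $\chi(y-x)$, where $\chi(r)=(1-r)\mathbf 1_{(0,1)}(r)$. This gives
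\[
\frac d{dt}\iint\chi|W^{+-}|+2\int|W^{+-}(t,x,x)|\,dx\le C\iint_{|x-y|\le1}\big(|W|+|Q_W|\big).
\]
Integrate in time. For $W^{-+}$, exchange $x$ and $y$.
\end{proof}

\subsection{Waves of different families}

\begin{lemma}\label{transv}
Let $a,b$ solve \eqref{K} with rates sufficiently close to $(1\mp\mu_i)/2$ and $(1\mp\mu_{i'})/2$, respectively. Then
\[
\int_J\!\int|a||b|\le CN_J(a)\big(N_J(b)+\sup|b|\big)+C\int_J\!\int|a||Q_b| .
\]
\end{lemma}

\begin{proof}
Take $i=1$; the other case is symmetric. Let $(x,\sigma)$ and $(y,\sigma')$ be the two states, and put $\xi=y+\sigma'-x-\sigma$. For a small fixed $\gamma>0$ define
\begin{equation}\label{phi}
\varphi(\xi)=\int_{-\infty}^\xi e^{-\gamma|r|}\,dr .
\end{equation}
For rates $(1\mp\mu)/2$, the generator of one particle maps $x+\sigma$ to $\sigma-2\sigma k^\sigma=\mu$. The jumps of $\xi$ have size $2$, and $|\varphi''|\le\gamma\varphi'$. Hence the generator of the pair maps $\varphi(\xi)$ to a function bounded below by $\varphi'(\xi)/2$. Testing the inequality for $|a|\otimes|b|$ with $\sup\varphi-\varphi(\xi)$ gives $\cO_J(a\otimes b)\le CN_J(a)N_J(b)$. Lemma~\ref{trace} now bounds the products $|a^\pm||b^\mp|$. For the other two products, integrate
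\[
\partial_\pm(|a^\pm||b^\pm|)+\tfrac25|a^\pm||b^\pm|\le|a^-||b^+|+|a^+||b^-|+|Q_a||b|+|a||Q_b| .\qedhere
\]
\end{proof}

\subsection{Waves of the same family}

In this subsection $a$ and $b$ solve \eqref{K} with the same rates. The next lemma is a kinetic version of the area estimate of \cite{BB1}.

\begin{lemma}\label{area}
We have $\cO_J(G^s_z,G^{s'}_{z'})\le C$ for all starting points, and
\[
\int_J\!\int|a\wedge b|\le CN_J(a)N_J(b).
\]
\end{lemma}

\begin{proof}
Restarting the earlier particle at the later time, we may assume $s=s'$. Let $W$ be the antisymmetrized product. By antisymmetry,
\[
W(t+3)=\frac12\iint\big(G^t_{z_1}\otimes G^t_{z_2}-G^t_{z_2}\otimes G^t_{z_1}\big)(t+3)\;W(t;dz_1,dz_2).
\]
The measure in parentheses has norm at most $2(1-o^2)$, where $o$ is the overlap of its two factors. By Lemma~\ref{kernel}(a), $o\ge c_1$ when the positions of $z_1,z_2$ differ by at most $1$. Thus
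\[
\|W(t+3)\|\le\|W(t)\|-c_1^2\,|W(t)|\big(\{|x-y|\le1\}\big).
\]
Integration in $t$ proves the first claim. The second follows by superposition and Lemma~\ref{trace}.
\end{proof}

When $b$ represents a solution of large variation, this bound is large. The following improvement is the central estimate of the paper. It does not depend on the length of $J$.

\begin{lemma}\label{local}
For all $\eta,M>0$ there is $\theta\in(0,1]$ with the following property. Suppose that $N_J(b)\le M$ and
\[
\sup|b|\le\theta,\qquad\|Q_b\|_J\le\theta,\qquad\|b(t_0)\|-\|b(t_1)\|\le\theta,\qquad\Big|\int_I(b^++b^-)(t,x)\,dx\Big|\le\theta
\]
for all $t\in J$ and all intervals $I$. Then every solution $a$ satisfies
\[
\int_J\!\int|a\wedge b|\le\eta\,N_J(a).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{trace} and superposition, it suffices to make $\cO_J(G^s_{z_0},b)$ as small as we wish, uniformly in $s\in J$ and $z_0$.

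\emph{Step 1: meeting probabilities.} Fix $s$ and a horizon $T\ge s$. Let $p_K(z,z')$ be the probability that two independent particles, starting from $z,z'$ at time $s$, come within distance $K$ of each other during $[s,T]$. We need three properties, with constants independent of $s$ and $T$.
\begin{enumerate}
\item[(a)] $\cO_{[s,T]}(G^s_z,G^s_{z'})\le Cp_1(z,z')$.
\item[(b)] The overlap of $G_z^s(t)$ and $G^s_{z'}(t)$ is at least $c_Kp_K(z,z')$ for $t\ge T+K+2$.
\item[(c)] Given $K$ and $e>0$, there exist $K',C'$ such that
\[
p_K(z,z'')\le C'p_{K'}(z',z'')+e
\]
whenever the position of $z'$ lies between those of $z$ and $z''$.
\end{enumerate}
For (a), stop the pair when its distance first becomes at most $1$. Nothing contributes to $\cO$ before that time, and afterwards Lemma~\ref{area} applies by the strong Markov property. For (b), stop the pair at distance $K$ and use Lemma~\ref{kernel}(a).

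To prove (c), let $X,Y,\Gamma$ be independent particles starting from $z,z',z''$, and condition on the path $\Gamma$. Take $\tau$ and $C_e$ from Lemma~\ref{kernel}(b). Let $t^*$ be the first time at which $X$ and $Y$ have the same position. If $X$ comes within $K$ of $\Gamma$ before $t^*$, then so does $Y$, which started between them. If the common position at $t^*$ is within $K+2\tau$ of $\Gamma$, then $Y$ is too.

In the remaining case, $X$ cannot come within $K$ of $\Gamma$ before $t^*+\tau$. By Lemma~\ref{kernel}(b) and the Markov property, the conditional probability that it does so later, up to time $T$, is at most $e$ plus $C_e$ times the corresponding probability for $Y$. Averaging gives (c) with $K'=K+2\tau$ and $C'=1+C_e$.

\emph{Step 2: a separating pair.} Fix a small $m>0$ and assume $\theta\le m/2$. Let $I$ be an interval whose left endpoint is the position of $z_0$ and which carries mass $m$ for $|b(s)|$. If there is no such interval, all waves to the right of $z_0$ have total mass at most $m$, and this side needs no further argument.

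The positive and negative parts of $b(s)$ on $I\times\{\pm\}$ both have mass at least $m/4$. Let $\pi_\pm$ be these parts, normalized to probability measures. Let $o(z_1,z_2)$ be the overlap of $G^s_{z_1}(t_1)$ and $G^s_{z_2}(t_1)$. Write $b(s)$ as $\frac m4(\pi_+-\pi_-)$ plus a remainder of norm $\|b(s)\|-m/2$. Evolving the two terms gives
\[
\|b(t_1)\|\le\|b(s)\|-\frac m2\iint o\,d\pi_+d\pi_-+\theta .
\]
On the other hand, $\|b(s)\|\le\|b(t_0)\|+\theta\le\|b(t_1)\|+2\theta$. Hence there are two states $z_1,z_2$ with positions in $I$ and $o(z_1,z_2)\le6\theta/m$. Label them so that $z_2$ is not to the left of $z_1$.

\emph{Step 3: conclusion.} Let $z$ lie to the right of $I$. Apply (c) twice, first replacing $z_0$ by $z_1$ and then $z$ by $z_2$. For any $e>0$ this yields constants $K'',C''$, depending only on $e$, such that
\[
p_1(z_0,z)\le C''p_{K''}(z_1,z_2)+e .
\]
Choose $T=t_1-K''-2$, assuming for the moment that $T\ge s$. By (b),
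\[
p_1(z_0,z)\le e+\frac{6C''\theta}{c_{K''}m}.
\]
The same argument applies on the left of $z_0$. Now use (a) for the waves present at time $s$, and Lemma~\ref{area} for those created later. On the remaining part of $[s,t_1]$, which has length at most $K''+2$, use $\sup|b|\le\theta$. We obtain, also when $T<s$,
\[
\cO_J(G^s_{z_0},b)\le C\Big(m+Me+\frac{MC''\theta}{c_{K''}m}+(K''+2)\theta\Big).
\]
Choose $m$ and $e$ small, and then $\theta$.
\end{proof}

\section{$\mathbf L^1$-stability estimates -- Proof of Theorem~\ref{kin}}\label{s4}

The semilinear system \eqref{rel1} has a smooth local solution, which can be continued while $|v|$ remains small. Its first derivatives remain bounded and integrable in $x$ on bounded time intervals. We work on an interval $[0,T]$ on which
\begin{equation}\label{boot1}
\sup|v|\le\alpha,\qquad \alpha=\Lambda\delta .
\end{equation}
The large constant $\Lambda$ will depend only on $M$, and $\alpha$ will be small depending on $M$. All estimates are independent of $T$.

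\subsection{The linearized equations}

Let $h=(h^+,h^-)$ solve the linearized system $\partial_\pm h^\pm=\pm DR(v)h$. Define its components by $h_i^\pm=l_i\cdot h^\pm$. Both $P=v_x$ and $V=v_t$ are such solutions. We put
\[
Y_j=V_j+\mu_jP_j,\qquad Z_j=|P_j|+|Y_j| .
\]
Since $R=\partial_+v^+$, we have $|R_j|\le CZ_j$.

\begin{lemma}\label{lin}
Each $h_i$ solves \eqref{K} with rates $k_i^\pm=(1\mp\mu_i)/2+O(\alpha)$, independent of $h$. The source $Q_i[h]$ is linear in $h$ and satisfies
\begin{equation}\label{source}
|Q_i[h]|\le C\sum_j\big(|h_j\wedge P_j|+|h_j\wedge Y_j|\big)+C\alpha\big(|h_1|Z_2+|h_2|Z_1\big).
\end{equation}
\end{lemma}

\begin{proof}
Regard $l_i$ and $R_i$ as functions of $v$. Then
\[
\partial_\pm h_i^\pm=\pm\,dR_i(h)+\big[dl_i(\partial_\pm v)\cdot h^\pm-dl_i(h)\cdot\partial_\pm v^\pm\big].
\]
By \eqref{key},
\[
dR_i(h)=\tfrac12(1+\lambda_i)h_i^--\tfrac12(1-\lambda_i)h_i^++R_i\,\omega_i(h).
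\]
At $v=0$, the quantity $l_k\cdot du(h)$ depends only on $h_k$. By \eqref{van}, the coefficient of $h_{i'}$ in $\omega_i(h)$ is therefore $O(\alpha)$. We include the part of $R_i\omega_i(h)$ containing $h_i$ in the rates. The rest is $O(\alpha)Z_i|h_{i'}|$.

The bracket is an antisymmetric bilinear form in $(\partial_\pm v,h)$. Its block pairing the $j$-components of the two arguments is an antisymmetric form on $\R^2$, hence a multiple of $h_j\wedge(\partial_\pm v)_j$. Its blocks pairing different families vanish at $v=0$, because \eqref{van} gives $l_i\cdot Dr_j\,r_k=0$ there for $j\ne k$. Finally, $(\partial_\pm v)_j=Y_j+(\pm1-\mu_j)P_j$.
\end{proof}

\subsection{Pointwise bounds on the derivatives}

Put $\beta=\sup(|P|+|V|+|R|)$, the supremum being taken over $[0,T]\times\R$. At $v=0$ the linearized system consists of two equations \eqref{K} with constant rates. The actual coefficients differ from these by $O(\alpha)$. Apply Duhamel's formula on $[0,t]$ if $t\le2n$, and on $[t-2n,t]$ otherwise. Lemma~\ref{smooth} gives
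\[
\sup|P|\le C\delta+Ce_n(\alpha+\sup|P|)+Cn\alpha\sup|P|,\qquad e_n\to0 .
\]
Moreover, \eqref{rel1} implies $R_t=-R+O(\alpha|R|+|P|)$ and $|V|\le C(|P|+|R|)$. Thus, for $n$ large and $n\alpha$ small,
\begin{equation}\label{beta}
\beta\le C(\delta+e_n\alpha)\le C\alpha .
\end{equation}

\subsection{Bounds on the wave strengths}

Let $\eta>0$ be a small constant depending only on $f$, to be fixed below. Let $M_1=CM$ with $C$ large, and take $\theta=\theta(\eta,M_1)$ from Lemma~\ref{local}. In addition to \eqref{boot1}, assume
\begin{equation}\label{boot2}
\|Q[P]\|_{[0,T]}+\|Q[V]\|_{[0,T]}\le\theta ,
\end{equation}
where the norms are summed over the two families. Then $N_J(P_j),N_J(Y_j)\le M_1$ for all $J\subset[0,T]$. Lemma~\ref{transv} gives
\begin{equation}\label{ZZ}
\int_0^T\!\!\int Z_1Z_2\le CM_1^2 .
\end{equation}

The function $\sum_j\|P_j(t)\|-\|Q[P]\|_{[0,t]}$ is continuous and nonincreasing, and its total decrease is at most $2M_1+1$. We can therefore divide $[0,T]$ into at most $n_M$ intervals $J=[t_0,t_1]$, with $n_M$ depending only on $M$, on each of which
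\[
\|P_j(t_0)\|-\|P_j(t_1)\|\le\theta,\qquad j=1,2 .
\]
Also, $P_j^++P_j^-=2\partial_xU_j+O(\alpha)|U_x|$, so its integral over any interval is $O(\alpha M_1)$. Together with \eqref{beta}, this shows that for small $\alpha$, \emph{Lemma~\ref{local} applies to $b=P_j$ on each of these intervals.}

Next we show that $y(t)=\sum_j\|Y_j(t)\|$ stays small. From \eqref{rel1} and $F=f(U)-R+O(|R|^2)$ we find
\begin{align*}
l_j\cdot(U_t+\mu_jU_x)&=l_j\cdot R_x+O(\alpha)|P|,\\
l_j\cdot(F_t+\mu_jF_x)&=l_j\cdot\big(R-\tfrac34U_x-\mu_jR_x\big)+O(\alpha)|P| .
\end{align*}
Thus $y$ and $\|R_x\|+\|R-\frac34U_x\|$ bound each other up to a constant factor and an error $O(\alpha M_1)$. In particular, $y(0)\le C\alpha M_1$.

Let $q_J=\|Q[P]\|_J+\|Q[V]\|_J$. For $h=P$ and $h=V$, all the determinants in \eqref{source} are multiples of $Y_j\wedge P_j$. Lemma~\ref{local} with $a=Y_j$, together with \eqref{ZZ}, gives
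\[
q_J\le C\eta\big(y(t_0)+q_J\big)+C\alpha M_1^2,\qquad \sup_Jy\le y(t_0)+q_J .
\]
Take $C\eta\le\frac12$ and iterate over the intervals. We obtain
\begin{equation}\label{small}
\sup_{[0,T]}y+\|Q[P]\|_{[0,T]}+\|Q[V]\|_{[0,T]}\le C_M\alpha .
\end{equation}
For small $\alpha$ this strictly improves \eqref{boot2}.

\subsection{Bounds on the amplitude}

Let $w_1,w_2$ be Riemann invariants of \eqref{sys}, with $\nabla w_j$ parallel to $l_j$ and $w_j=u_j+O(|u|^2)$. Define $u^\pm$ by $u^\pm\pm f(u^\pm)=v^\pm$, and put $w^\pm=w_1(u^\pm)$. By \eqref{param},
\[
u^\pm=u+\sum_i\frac{1\pm\lambda_{i'}}{1\pm\lambda_i}\,\frac{R_i\,r_i}{\lambda_i-\lambda_{i'}}+O(|R|^2).
\]
Consequently
\[
w^--w^+=\tfrac83R_1+O(\alpha|R_1|+R_2^2),\qquad \partial_\pm w^\pm=\pm\frac{R_1}{1\pm\mu_1}+O(\alpha|R_1|+R_2^2).
\]
Eliminating $R_1$, we find bounded rates $\kappa^\pm=(1\mp\mu_1)/2+O(\alpha)$ such that
\begin{equation}\label{coop}
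(\mathcal Lw)^\pm:=\partial_\pm w^\pm-\kappa^\pm(w^\mp-w^\pm)=O(R_2^2).
\end{equation}
The operator $\mathcal L$ satisfies the comparison principle.

By \eqref{key}, $|R_2|+|\partial_xR_2|\le CZ_2$. Hence
\[
R_2^2(t,x)\le C\beta\int_{x-1}^{x+1}Z_2(t,y)\,dy .
\]
Let $\bar b\ge0$ solve \eqref{K} with the rates $k_2^\pm$, and with data and source equal to the sums of the absolute values of those of $P_2$ and $Y_2$. Then $Z_2\le|\bar b|$ and $\|\bar b(t)\|\le2M_1$. With $\varphi$ as in \eqref{phi}, set
\[
\Psi^\sigma(t,x)=\sum_{\sigma'=\pm}\int\varphi(y+\sigma'-x+\sigma)\,\bar b^{\sigma'}(t,y)\,dy .
\]
We have $-\sigma+2\sigma\kappa^\sigma=\frac12+O(\alpha)$ and $\sigma'-2\sigma'k_2^{\sigma'}=\frac12+O(\alpha)$. The computation in Lemma~\ref{transv} therefore gives
\[
0\le\Psi^\pm\le CM_1,\qquad(\mathcal L\Psi)^\pm\ge C^{-1}\int_{x-1}^{x+1}|\bar b|\,dy .
\]
Comparison in \eqref{coop} yields $|w^\pm|\le C\delta+C\beta\Psi^\pm$. The same argument, with the families exchanged and $x$ reflected, applies to $w_2(u^\pm)$. Using \eqref{beta}, we conclude that
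\[
\sup|v|\le CM_1(\delta+e_n\alpha).
\]
Choose $n$ so that $CM_1e_n\le\frac14$, and choose $\Lambda\ge4CM_1$. Then $\sup|v|\le\alpha/2$, which strictly improves \eqref{boot1}.

The constants are chosen in the order $\eta,M_1,\theta,n,\Lambda,\delta_*$. By continuity, the solution is global and \eqref{boot1}--\eqref{small} hold for all $T$. In particular it remains in $\cK(C_*M,C_M\delta)$.

\subsection{Bounds on perturbations}

Let $h$ be a solution of the linearized system with smooth, compactly supported data. On one of the intervals $J$ above, put
\[
m=\sum_jN_J(h_j),\qquad \mathcal W=\sum_j\int_J\!\int\big(|h_j\wedge P_j|+|h_j\wedge Y_j|\big),\qquad \mathcal X=\sum_j\int_J\!\int|h_j|Z_{j'} .
\]
These quantities are finite. Apply Lemma~\ref{local} to the first determinant, and Lemma~\ref{area} with \eqref{small} to the second. This gives
\[
\mathcal W\le(\eta+C_M\alpha)\,m .
\]

To estimate $\mathcal X$ by Lemma~\ref{transv}, we must bound $|h_j|(|Q_{j'}[P]|+|Q_{j'}[V]|)$. By \eqref{source}, this is at most
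\[
C|h_j|\,|P_j\wedge Y_j|+C\beta|h_j|Z_{j'} .
\]
The identity $(P_j\wedge Y_j)h_j=(h_j\wedge Y_j)P_j-(h_j\wedge P_j)Y_j$ controls the first term. Hence
\[
\mathcal X\le CM_1m+C\beta(\mathcal W+\mathcal X),
\]
and so $\mathcal X\le CM_1m$ for small $\alpha$. By \eqref{source},
\[
\|Q[h]\|_J\le(C\eta+C_M\alpha)\,m\le m/2 ,
\]
provided that $\eta$, and then $\alpha$, are small enough. It follows that $m\le2\sum_j\|h_j(t_0)\|$. Iterating over the intervals,
\begin{equation}\label{tangent}
\|h(t)\|\le C\,2^{n_M}\|h(0)\|\qquad\text{for all }t\ge0 .
\end{equation}

Finally, join two data in $\cK(M,\delta)$ by a segment in the coordinates $(U,R)$. The derivative of the solution along this segment solves the linearized system. The propagation speeds are $\pm1$, so we may cut off its initial value outside a neighborhood of $[a-t,b+t]$. Integrating \eqref{tangent} along the segment gives \eqref{kinlip}. This proves Theorem~\ref{kin}.\qed

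\section{A Lipschitz continuous evolution operator -- Proof of Theorem~\ref{main}}\label{s5}

\subsection{The relaxation limit}

Fix $M$. Let $\delta',L'$ be constants for which Theorem~\ref{kin} holds with each of the bounds $M$, $C_*M$ and $C_*^2M$. Set
\[
\cD'=\cD(C_*^2M,\delta'),\qquad\cD''=\cD(C_*M,\delta'/L').
\]
For $\bar u\in\cD'$, let $U^\eps(0)$ be the mollification of $\bar u$ at scale $\sqrt\eps$, and take $R^\eps(0)=\frac34\eps\,\partial_xU^\eps(0)$. If $\bar u\in\cD(M_0,\delta_0)$ with $\delta_0>0$, these data belong to $\cK(M_0,\delta_0)$ in the variable $x/\eps$, for all small $\eps$.

The corresponding solutions of \eqref{rel} have uniformly bounded variation. The functions $U^\eps$ are uniformly Lipschitz in time with values in $\mathbf L^1$, and $\|R^\eps(t)\|_{\mathbf L^1}\le C_M\eps$. By Helly's theorem and a diagonal argument, they converge along a fixed sequence $\eps_n\to0$ for a countable $\mathbf L^1_{loc}$-dense subset of $\cD'$. By \eqref{kinlip} they converge for all $\bar u\in\cD'$. The limit $\cS_t\bar u$ is a weak solution of \eqref{sys}. It commutes with translations, and
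\begin{equation}\label{Slip}
\int_a^b|\cS_t\bar u-\cS_t\bar v|\,dx\le L'\int_{a-t}^{b+t}|\bar u-\bar v|\,dx .
\end{equation}
Taking for $\bar v$ a translate of $\bar u$ gives
\begin{equation}\label{STV}
\TV\{\cS_t\bar u;(a,b)\}\le L'\,\TV\{\bar u;(a-t,b+t)\}.
\end{equation}

Estimate \eqref{kinlip} has a further consequence.
\begin{enumerate}
\item[$(*)$] Suppose that solutions of \eqref{rel} have rescaled data in $\cK(C_*^2M,\delta')$, and that $U^\eps(0)\to\bar u\in\cD'$ in $\mathbf L^1_{loc}$. Then $U^{\eps_n}(t)\to\cS_t\bar u$.
\end{enumerate}
If $\bar u\in\cD''$, we may apply $(*)$ starting from time $s$. Thus $\cS_{t+s}\bar u=\cS_t\cS_s\bar u$.

For $\bar u\in\cD(M,\delta)$ with $\delta$ small, the bounds in Theorem~\ref{main}(i), with $C_0=C_*$, and estimate (ii) are now established. It remains to prove admissibility and uniqueness.

\subsection{Identification of trajectories}

Call a shock $(u^-,u^+,s)$ \emph{invariant} if $\cS_t$ maps the corresponding Riemann datum to its translate by $st$, for all $t$. The next lemma follows the idea of \cite{BDL}. We give a proof because the variation here is large.

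\begin{lemma}\label{ident}
Let $u:[0,T]\to\cD''$ be a weak solution, continuous in $\mathbf L^1_{loc}$, all of whose approximate jumps are invariant. Then $u(t)=\cS_tu(0)$.
\end{lemma}

\begin{proof}
For $\tau>0$ put
\[
e_\tau(t,x)=\frac1{\tau^2}\int_{x-\tau}^{x+\tau}\big|u(t+\tau)-\cS_\tau u(t)\big|\,dy .
\]
Telescope along a time grid of step $\tau$, using \eqref{Slip} and the semigroup identity, and average over the offset of the grid. This shows that it suffices to prove $\iint e_\tau\,dx\,dt\to0$ on bounded subsets of $[0,T-\tau]\times\R$.

Let $\mathfrak m=|D_xu|$, $B=[t,t+\tau]\times[x-2\tau,x+2\tau]$, and $\nu=\TV\{u(t);[x-2\tau,x+2\tau]\}$. Let $A_0=A(u(t,x))$, whose eigenvalues lie in $(-1,1)$. Any weak solution $w$ satisfies
\[
w_t+A_0w_x=-(f(w)-A_0w)_x .
\]
Use this to compare both $u(t+\cdot)$ and $\cS_\cdot u(t)$ with the solution of the linear equation having the same datum. In the domain of dependence of $[x-\tau,x+\tau]$, the variation of $\cS_\cdot u(t)$ at each time and its distance from $u(t,x)$ are at most $CL'\nu$, by \eqref{Slip} and \eqref{STV}. Therefore
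\begin{equation}\label{flat}
e_\tau(t,x)\le C_M\Big(\frac{\nu^2}{\tau}+\frac1{\tau^2}\int_B|u-u(t,x)|\,d\mathfrak m\Big).
\end{equation}
At a jump point, the integrand is the larger of its two one-sided values.

Fix $\kappa>0$ and work in a bounded region. We use the structure of $BV$ functions \cite{AFP} and Egorov's theorem. Up to $\mathfrak m$-measure $\kappa$, the jump points with $|u^+-u^-|>\kappa$ lie in a compact set $K$ with two properties: $K$ is contained in finitely many Lipschitz graphs, and the blow-ups of $u$ converge uniformly on $K$. Since $u$ is Lipschitz in time with values in $\mathbf L^1$, this convergence holds on every time slice.

Invariance of the shocks and \eqref{Slip} then give $e_\tau=o(1/\tau)$ uniformly on the $5\tau$-neighborhood of $K$. This neighborhood has area $O(\tau)$, so its contribution tends to zero. Outside it the boxes $B$ do not meet $K$. Integrating \eqref{flat} and using Fubini's theorem and dominated convergence, we get
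\[
\limsup_{\tau\to0}\iint e_\tau\le C_M\int_{K^c}|u^+-u^-|\,d\mathfrak m\le C_M(1+T)\kappa .
\]
Here $u^+=u^-$ at points of approximate continuity. Let $\kappa\to0$.
\end{proof}

\begin{lemma}\label{shocks}
Every Liu-admissible shock with sufficiently small states is invariant.
\end{lemma}

\begin{proof}
Let $(u^-,u^+,s)$ belong to the $i$-th family, with $|u^\pm|\le\rho$. Consider the states $(U,F)$ such that
\[
R_{i'}=0,\qquad F-sU=f(u^-)-su^- .
\]
By \eqref{param}, their base points satisfy
\[
f(u)-f(u^-)-s(u-u^-)=\frac{\lambda_{i'}-s}{\lambda_{i'}-\lambda_i}\,R_i\,r_i(u).
\]
The implicit function theorem gives $u_{i'}$ and $R_i$ as smooth functions of $(u_i,s)$. So these states form a curve parametrized by $u_i$.

Let $\sigma(u_i)$ denote the speed along the Hugoniot curve from $u^-$. The function $R_i$ vanishes at $u_i=u_i^-$. The quotient $R_i/(u_i-u_i^-)$ vanishes when $s=\sigma(u_i)$, and its derivative in $s$ is $-1+O(\rho)$. Hence
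\[
R_i=c\,(u_i-u_i^-)(\sigma(u_i)-s)\qquad\text{with }c>0 .
\]

Along the curve, $dF=s\,dU$ and $R_{i'}\equiv0$. Identity \eqref{key} gives $l_{i'}\cdot dU=0$, so $dU/du_i=c'r_i$ with $c'=1+O(\rho)$. A travelling wave of \eqref{rel1} with speed $s$ solves $F'=sU'$ and $(1-s^2)U'=R$. On our curve this reduces to the scalar equation
\[
(1-s^2)\,c'\,u_i'=R_i .
\]

By Liu's condition, $R_i$ is zero or has the sign of $u_i^+-u_i^-$ between the end states. Let $E$ be its zero set on the closed interval with endpoints $u_i^\pm$. Each gap of $E$ is crossed by a travelling wave, directed from $u^-$ towards $u^+$. This wave belongs to $\cK(1,C\rho)$, because its variation is $O(\rho)$ and $s^2=\frac14+O(\rho)$. By $(*)$, the shock joining the two ends of each gap is invariant.

For $r>0$, choose a monotone function with values in $E$ whose jumps are exactly the gaps of $E$. Take it equal to $u_i^-$ for $x<0$ and to $u_i^+$ for $x>r$. Let $w_r(x)$ be the corresponding state on the curve. Then $f(w_r)-sw_r$ is constant, so $w_r(x-st)$ is a weak solution. By Lemma~\ref{ident} it is a trajectory of $\cS$. Let $r\to0$ and use \eqref{Slip}.
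\end{proof}

By these two lemmas there is $\delta_1>0$ such that every admissible solution with values in $\cD(C_*M,\delta_1)$ is a trajectory of $\cS$. Taking $L\delta\le\delta_1$ proves (iii). In particular, on small Riemann data $\cS$ coincides with the known admissible solution.

Finally, let $\bar u\in\cD(M,\delta)$. With $\delta$ small enough, the last observation applies to all Riemann problems between values of $u(t)=\cS_t\bar u$. Suppose $u$ has an approximate jump $(u^-,u^+,s)$ at $(t_0,x_0)$. By the semigroup identity and \eqref{Slip}, the blow-up of $u$ at this point coincides, for positive times, with the admissible solution of the Riemann problem $(u^-,u^+)$. That solution is therefore the single shock $(u^-,u^+,s)$, which is thus Liu-admissible.

Hence $u$ is an admissible solution. Together with Lemma~\ref{normal}, this completes the proof of Theorem~\ref{main}.\qed

\appendix
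\section{Auxiliary lemmas}

\begin{lemma}\label{kernel}
The following statements hold uniformly for rates in $[\frac15,\frac45]$.
\begin{enumerate}
\item[(a)] If the positions of $z,z'$ differ by at most $K$, the overlap of $G^s_z(s+K+2)$ and $G^s_{z'}(s+K+2)$ is at least a constant $c_K>0$.
\item[(b)] For each $e>0$ there exist $\tau,C_e$ such that, if $z,z'$ have the same position, then
\[
G^s_z(s+\tau)\le C_e\,G^s_{z'}(s+\tau)+\nu
\]
for a nonnegative measure $\nu$ of mass at most $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=(x,\sigma)$ and $\tau\ge2$. Expand $G^s_z(s+\tau)$ according to the number of reversals. The term without reversals is an atom at $x+\sigma\tau$. The other terms have a total density bounded by a constant depending only on $\tau$. The terms with one and two reversals give a positive lower bound, also depending only on $\tau$, for the density on $\{|y-x|\le\tau-1\}\times\{\pm\}$. This proves (a).

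To end outside this set, the particle must spend a total time less than $1/2$ with one of the two velocities. The probability of this tends to zero as $\tau\to\infty$, uniformly in the rates. Together with the two density bounds, this proves (b).
\end{proof}

\begin{lemma}\label{smooth}
Let $E_t$ be the solution operator of \eqref{K} with constant rates and no source. It is uniformly bounded on $\mathbf L^\infty$, and there is a sequence $e_n\to0$ such that
\[
\|E_{2n}\,\partial_xa\|_{\mathbf L^\infty}\le e_n\big(\|a\|_{\mathbf L^\infty}+\|\partial_xa\|_{\mathbf L^\infty}\big).
\]
\end{lemma}

\begin{proof}
The operator $E_t$ is a convolution with a $2\times2$ matrix of nonnegative measures, each column having total mass one. Any such operator has norm at most $2$ on $\mathbf L^\infty$.

By the lower bound in the preceding proof, $E_2=c\Pi+(1-c)\Pi'$ for some $c\in(0,1)$. Here $\Pi'$ is an operator of the same kind, and $\Pi$ averages the two velocities and convolves with $\rho=\frac12\mathbf 1_{[-1,1]}$. Expand $E_2^n$. A term with $m\ge1$ factors $\Pi$ contains the scalar convolution factor $\rho^{*m}$. This function is symmetric and unimodal, so $\TV\{\rho^{*m}\}=2\max\rho^{*m}\to0$ as $m\to\infty$. For each fixed $m_0$, the total weight of the terms with $m\le m_0$ tends to zero as $n\to\infty$. The claim follows.
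\end{proof}

\end{document}
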